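\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollaryI}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathscr{X}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\D}{\mathscr{D}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{H\!H}
\newcommand{\HT}{H\!T}
\newcommand{\ot}{\otimes}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\hF}{\widehat{F}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
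\DeclareMathOperator{\rk}{rk}

\title[Hochschild cohomology of tame orbifolds]{The Hochschild cohomology ring of a tame orbifold in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cup product on the Hochschild cohomology of a smooth tame Deligne--Mumford stack over a field of characteristic $p$, or over any Noetherian $\Z_p$-algebra, provided $p$ exceeds the cohomological dimension of the stack by at least two. For global quotients, Negron and Schedler computed an associated graded algebra of this ring, which detects only transverse intersections of fixed loci. We compute the ring itself. After a correction of the Hochschild--Kostant--Rosenberg map, each intersection contributes a single term, built from a Gysin map and a Pfaffian of the Atiyah class. To remove all other terms we let the absolute Galois group of $\Q$ act on the cup product, and compare Hodge--Tate weights for Jacobians of Belyi curves.
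\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a Noetherian $\Z_p$-algebra, for example a field of characteristic $p$ or the Witt vectors of a perfect field. An \emph{orbifold} is a smooth separated Deligne--Mumford stack $\X$, of finite type and pure relative dimension $d$ over $k$, whose automorphism groups have order prime to $p$. We write $\nu$ for its cohomological dimension, the largest degree in which a quasi-coherent sheaf has cohomology. Over a field one has $\nu\le d$.

Our subject is the algebra $\HH^\bullet(\X)=\Ext^\bullet_{\X^2}(\Delta_*\O_\X,\Delta_*\O_\X)$. Negron and Schedler \cite[Theorem 1.1]{NS} studied it for the quotient $\X=[X/G]$ of a smooth quasi-projective variety by a finite group, over a field of characteristic $0$ or of characteristic $p>d$ prime to $|G|$. They identified its associated graded algebra, for the local-to-global filtration, with
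\begin{equation}\label{eq:NS}
H^\bullet\Big(X,\bigoplus\nolimits_{g\in G}T^{poly}_{X^g}\ot\det(N_{X^g})\Big)^G .
\end{equation}
In that algebra the sectors $g$ and $h$ multiply only along transverse components of $X^g\cap X^h$. They also showed that it can differ from $\HH^\bullet(\X)$. Here we find the missing terms, by a method which works in positive and mixed characteristic.

\subsection{The structure of Hochschild cohomology}

Let $\iota:\I\to\X$ be the inertia stack and $N$ the normal bundle of $\iota$. Put
\[
\HT^\bullet(\X)=H^\bullet(\I,T_\I^{poly}\ot\det N),
\]
with $\wedge^qT_\I$ in degree $q$ and $\det N$ in degree $\rk N$. For a global quotient this is \eqref{eq:NS}.

Let $Y$ be a connected component of the classical stack of points of $\X$ with two automorphisms $g,h$. The map $j:Y\to\I$, $(g,h)\mapsto gh$, has a normal bundle $C$. It is a quotient of the excess bundle $E=T/(T^g+T^h)$, and we call the kernel $R$. The Atiyah class of $\X$ gives a class $Q\in H^1(Y,T_Y\ot\wedge^2R^\vee)$, by formula \eqref{eq:Q}. Set $c=\rk C$ and $r=\rk R$.

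\begin{theorem}\label{thm:main}
Let $\X$ be an orbifold over $k$ with $p>\nu+1$. There is a class $\tau\in1+\bigoplus_{i\ge1}H^i(\I,\Omega^i_\I)$ such that contraction with $\tau$, followed by the Hochschild--Kostant--Rosenberg map, is an isomorphism of graded algebras
\[
(\HT^\bullet(\X),\star)\overset{\cong}\longrightarrow\HH^\bullet(\X).
\]
Here $\star=\sum_Y\star_Y$, and the summands are as follows.
\begin{enumerate}
\item[(i)] If $r$ is odd, then $\star_Y=0$.
\item[(ii)] If $r$ is even, then $\alpha\star_Y\beta=j_*(\Pf(Q)\cdot\bar\alpha\cdot\bar\beta)$. The bar denotes restriction to $Y$ followed by projection to $T_Y^{poly}$, and $j_*$ is the Gysin map (Definition \ref{def:star}).
\end{enumerate}
In particular, $\HH^\bullet(\X)$ has a second algebra grading, in which $H^\bullet(\I,\wedge^qT_\I\ot\det N)$ has degree $q+\frac12\rk N$.
\end{theorem}

The term $\star_Y$ raises the degree in sheaf cohomology by $c+r/2$. So the terms which survive in the associated graded algebra are those with $E=0$. These are the transverse intersections of \cite{NS}, where the determinants are normalized differently.

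\begin{corollaryI}
Let a finite group $G$ act on a smooth quasi-projective variety $X$ over a field of characteristic $p\nmid|G|$. If $p>\dim X+1$, or merely $p>\nu+1$, then $\HH^\bullet([X/G])$ is isomorphic to \eqref{eq:NS} with the product $\star$.
\end{corollaryI}

Since the bound involves only $\nu$, it allows many primes $p\le d$. It also allows $p=d+1$ if $X$ has no proper component, because then $\nu<d$. By a change of base the theorem holds over fields of characteristic $0$ as well (Section \ref{sect:descent}).

One case in the range of \cite{NS} is not completely settled, namely $p=d+1$ when $X$ has a proper component. For odd $p$ we obtain the formula there up to one possible extra term, which lies entirely in the untwisted sector (Proposition \ref{prop:border}). We do not know whether that term can always be removed. We also give no closed formula for $\tau$, which is not needed to describe the ring.

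\subsection{Galois symmetry}

Hochschild classes are distributions on the derived loop group of $\X$, and the cup product is convolution. A calculation in exponential coordinates shows that $\star_Y$ is the leading term of the contribution of $Y$. The difficulty is to remove the lower terms.

The group $\Gal(\overline\Q/\Q)$ acts on the free profinite group on two letters, hence on pairs of loops. We show that this action rescales the contribution of $Y$ by a character. Up to a cyclotomic twist, the character is the determinant of a piece of the Tate module of the cover of $\mathbb{P}^1$ with monodromies $g$, $h$ and $(gh)^{-1}$. A lower term can survive only if this determinant is congruent modulo $p$ to a power of the cyclotomic character of the wrong weight. For $p>\nu+1$ this cannot happen.

\subsection{References to related literature}

For varieties in characteristic $0$ the theorem is due to Kontsevich and Calaque--Van den Bergh \cite{Kon,CV}, with $\tau$ a square root of the Todd class. Linear actions were treated by Shepler and Witherspoon \cite{SW}. The additive decomposition is due to Arinkin--C\u{a}ld\u{a}raru--Hablicsek \cite{ACH} for global quotients, and was extended to Deligne--Mumford stacks in \cite{FPSS}. The splitting of sheaves behind it can fail when $p$ is small \cite{ABM}.

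In characteristic $0$, C\u{a}ld\u{a}raru and Huang \cite{CH} view the cup product as convolution and propose candidate products and a bigrading, partly modelled on \cite{FG}. We adopt their viewpoint but do not use their products.

Comparing convolutions of invariant distributions by conjugating the variables is the idea of Kashiwara and Vergne \cite{KV}. Alekseev, Enriquez and Torossian \cite{AT,AET} showed that the pentagon relation makes the resulting Jacobian a cocycle, and \cite{AET} notes the profinite form of the relevant identity. Section \ref{sect:galois} adapts their argument. Galois weights were used to prove formality with torsion coefficients by Cirici and Horel \cite{CiH}.

\subsection{Organization of the paper}

Section \ref{sect:prelim} concerns the loop group. Section \ref{sect:normal} defines $\star$, and Section \ref{sect:module} gives the additive identification. The leading term of the product is found in Section \ref{sect:leading} and its symmetries in Section \ref{sect:galois}. Section \ref{sect:proof} proves Theorem \ref{thm:main}. Two appendices supply the facts we need about braids and Galois characters.

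\section{Preliminaries}\label{sect:prelim}

\subsection{Notations}

We assume $p>\nu+1$ until Section \ref{sect:border}. If $p=2$ then $\nu=0$, and every class which we divide by $2$ lies in a zero group. Write $T=T_\X$ and $\Omega=\Omega_\X$, also for their pullbacks. Fix a common multiple $M$, prime to $p$, of the orders of the automorphism groups, and a positive primitive root $n_0$ modulo $p$. Derived stacks are modelled on simplicial commutative rings \cite{TV}, and functors are derived.

For a vector bundle $V$ on a stack $Z$, let $V[-1]$ be the derived stack over $Z$ with structure sheaf $\Sym(V^\vee[1])=\bigoplus_q\wedge^qV^\vee[q]$. Homotopy classes of $Z$-maps $S\to V[-1]$ form the module $H^{-1}(S,V)$. The dual of the structure sheaf is $V^{poly}=\bigoplus_q\wedge^qV[-q]$, and addition on $V[-1]$ induces the wedge product on $V^{poly}$. We call $q$ the \emph{polyvector degree} and write $\det V$ for the top summand of $V^{poly}$. The Koszul sign rule applies throughout.

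Let $\mathcal C$ be the homotopy category of affine maps $\pi:S\to\X$ of derived stacks with $\pi_*\O_S$ perfect. It has finite products. A \emph{distribution} on $S$ is an element of $\Ext^\bullet(\pi_*\O_S,\O_\X)=H^\bullet(S,\pi^!\O_\X)$. Distributions push forward, and can be multiplied by functions. Let $\n(S)\subset H^0(S,\O_S)$ be the ideal of functions vanishing on the classical truncation. It is nilpotent, so the group $1+\n(S)$ is uniquely divisible by every integer prime to $p$.

\subsection{The loop group}

Let $\G=\X\times_{\X^2}\X$ be the derived loop stack. Put $\A=\pi_*\O_\G=\Delta^*\Delta_*\O_\X$ and $\D=\A^\vee$. Then $\G$ is a group in $\mathcal C$, since $\G(S)$ is the group of homotopy classes of automorphisms of $\pi:S\to\X$. Write $m$ for its multiplication and $[n]$ for the $n$-th power map. We use three formal facts.
\begin{enumerate}
\item[(G1)] An automorphism of $\pi$ gives a monoidal automorphism of $\pi^*$. So $\G$ acts on every object of the quasi-coherent derived category $D(\X)$, compatibly with tensor products, and \emph{every} morphism is equivariant.
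\item[(G2)] A point of $\G(S)$ is a map $S\to\G$ with an identification of the composite to $\X$ with $\pi$. Changing the identification by an element of $\G(S)$ conjugates the point by that element. Thus the action on $\A$ is conjugation, and by (G1) every function on $\G$ is a class function.
\item[(G3)] By adjunction $\HH^\bullet(\X)$ is the space of distributions on $\G$. The comonad $\Delta^*\Delta_*$ is $\A\ot-$, with comultiplication $m^*$. Hence the cup product is $\alpha*\beta=m_*(\alpha\ot\beta)$.
\end{enumerate}

The classical truncation of $\G$ is $\I$. Let $\G_e\subset\G$ be the open and closed subgroup supported on the unit section. By the local Hochschild--Kostant--Rosenberg theorem its structure sheaf $\A_e$ has homotopy algebra $\wedge^\bullet\Omega$. The identification $\pi_1\A_e=\Omega$ is standard up to one universal sign, which we fix in Section \ref{sect:excess}.

\begin{lemma}\label{lem:exp}
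There is a unique isomorphism $T[-1]\to\G_e$, $\xi\mapsto e^\xi$, which is the identity on $\pi_1$ and satisfies $e^{n\xi}=(e^\xi)^n$ for $n\in\Z$. For $x\in\G(S)$ and $\xi,\eta\in H^{-1}(S,T)$ one has
\begin{equation}\label{eq:BCH}
xe^\xi x^{-1}=e^{x\xi},\qquad \log(e^\xi e^\eta)=\xi+\eta+\tfrac12[\xi,\eta]+\cdots.
\end{equation}
The bracket is skew. The omitted terms are finitely many multilinear operations of degree at least $3$, given by morphisms in $D(\X)$ and applied to $\xi$ and $\eta$.
\end{lemma}

\begin{proof}
The map $[n]^*$ acts by $n$ on $\pi_1\A_e$, hence by $n^i$ on $\pi_i\A_e$. So $\prod_{i=1}^d([n_0]^*-n_0^i)$ vanishes on $\tau_{\ge1}\A_e$. Grouping the factors by the class of $i$ modulo $p-1$ gives comaximal polynomials over $\Z_p$. We obtain a summand $\A'$ of $\tau_{\ge1}\A_e$, stable under all $[n]^*$, whose homotopy sheaves are the $\Omega^i$ with $i\equiv1\pmod{p-1}$.

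For $i\ge p$ both $\Ext^{i-1}(\Omega,\Omega^i)$ and $\Ext^i(\Omega,\Omega^i)$ vanish. Hence $\Hom(\Omega[1],\A')=\Hom(\Omega,\Omega)$. Thus there is a unique map $\Omega[1]\to\A_e$ which is the identity on $\pi_1$ and on which each $[n]^*$ acts by $n$. It extends to an equivalence $\Sym(\Omega[1])\to\A_e$. This is the exponential, and it is equivariant by (G1) and (G2).

The group law is a map $\Omega[1]\to\bigoplus\Omega^i[i]\ot\Omega^{i'}[i']$. A nonzero component has $i+i'-1\le\nu$, so $i,i'<p$. It therefore lifts to $\Omega[1]^{\ot(i+i')}$, that is, to a multilinear operation. The unit axiom gives the terms with $ii'=0$, and $e^\xi e^{-\xi}=1$ shows that the bilinear term is skew.
\end{proof}

By \eqref{eq:BCH} the bracket is the linear term of the action of $\G_e$ on $T$. In other words it is the Atiyah class of $T$ \cite{Kap,Mar}, with its sign fixed by \eqref{eq:BCH}.

\subsection{Profinite words}

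Let $\hF_n$ be the free profinite group on $n$ letters.

\begin{lemma}\label{lem:words}
The quotient $\G(S)/\G_e(S)$ is finite of order prime to $p$. Elements of $\hF_n$ can be evaluated on $n$-tuples in $\G(S)$, naturally in $S$ and compatibly with substitution.
\end{lemma}

\begin{proof}
The quotient embeds in a product of automorphism groups, one for each connected component of $S$.

Let $\Gamma\subset\G(S)$ be finitely generated. Then $\Gamma\cap\G_e(S)$ is finitely generated too. Let $\mathfrak v\subset H^{-1}(S,T)$ be the smallest $\Z_p$-submodule which contains the logarithms of its generators and is closed under the operations in \eqref{eq:BCH}. Iterated operations of large degree vanish because $\O_S$ is bounded, so $\mathfrak v$ is finitely generated. Hence $e^{\mathfrak v}$ is a profinite group containing $\Gamma\cap\G_e(S)$. In particular it does not depend on the generators, so $\Gamma$ normalizes it by (G1).

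Thus $\Gamma e^{\mathfrak v}$ is profinite, and we evaluate words in it. Enlarging $\Gamma$ or changing $S$ induces $\Z_p$-linear maps on $\mathfrak v$, hence continuous homomorphisms. This gives the compatibilities.
\end{proof}

In particular $[\lambda]:\G\to\G$ is defined for $\lambda\in\widehat\Z$, and $(e^\xi)^\lambda=e^{\lambda\xi}$. When $\lambda$ is used as a scalar we mean its image in $\Z_p$.

\section{Relations between normal bundles, and the product $\star$}\label{sect:normal}

\subsection{The excess bundle}

Since fixed loci of tame actions are smooth, so are $\I$ and each $Y$. Fix $Y$. The automorphisms $g,h$ generate a finite group $H$, which acts on $T|_Y$ with invariants $T_Y$. Let $P_g,P_h,P_{gh},P_H$ be the averaging projectors onto the respective invariants. Put
\[
N_g=T/T^g,\quad N_Y=T/T_Y,\quad E=T/(T^g+T^h),\quad C=(P_{gh}-P_H)T.
\]
Then $j^*T_\I=T^{gh}=T_Y\oplus C$.

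\begin{lemma}\label{lem:seq}
The operator $P_{gh}(g-1)$ induces a surjection $E\to C$. If $R$ is its kernel, there are exact sequences of vector bundles
\[
0\to N_Y\to N_g\oplus N_h\to E\to0,\qquad 0\to R\to E\to C\to0,\qquad 0\to C\to N_Y\to N_{gh}\to0,
\]
where the map to $E$ is $(v,v')\mapsto v'-v$. The surjections $T\to E\to C$ split.
\end{lemma}

\begin{proof}
The operator equals $P_{gh}g(1-h)$, so it kills both $T^g$ and $T^h$. Its image lies in $C$. Suppose a functional on a fibre of $C$ kills this image. Its composite with $P_{gh}-P_H$ is invariant under $gh$ and $g$, hence under $H$, and so vanishes on $C\subset\ker P_H$. This proves surjectivity, and exactness is then clear.

The same constructions apply to the regular representation of $H$ over $\Z[1/|H|]$. There they give modules of constant fibre rank, which are therefore projective over the group ring. So all surjections between them split. Now tensor with $T$ over the group ring.
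\end{proof}

We fix splittings $E=R\oplus C\subset T$. The lemma gives
\begin{equation}\label{eq:det}
\det N_g\ot\det N_h\cong\det E\ot\det N_Y\cong(\det R\ot\det C)\ot(\det C\ot\det N_{gh}),
\end{equation}
and in particular $\rk N_g+\rk N_h-\rk N_{gh}=r+2c$.

\subsection{The Pfaffian and the product}

For $z\in R$ let $w(z)\in\ker P_{gh}$ be the solution of $(1-gh)w(z)=g(1-h)z$. The formula
\begin{equation}\label{eq:Q}
Q(z)=\tfrac12P_H\big[(g-1)z,\,w(z)\big]
\end{equation}
defines a quadratic map $R[-1]\to T_Y[-1]$, that is, a class in $H^1(Y,T_Y\ot\wedge^2R^\vee)$. Let $\Pf(Q):\det R\to T_Y^{poly}$ be the restriction of the pushforward $Q_*:R^{poly}\to T_Y^{poly}$. It vanishes if $r$ is odd or $r/2>\nu$. Otherwise it is
\[
Q^{r/2}/(r/2)!\ \in\ H^{r/2}(Y,\wedge^{r/2}T_Y\ot\wedge^rR^\vee).
\]

\begin{definition}\label{def:star}
Let $\alpha,\beta\in\HT^\bullet(\X)$. Pull them back along $g,h:Y\to\I$, apply $P_H$ to the polyvectors, and multiply. This gives
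\[
\bar\alpha\cdot\bar\beta\in H^\bullet(Y,T_Y^{poly}\ot\det N_g\ot\det N_h).
\]
Use \eqref{eq:det}, apply $\Pf(Q)$ to $\det R$, include the first copy of $\det C$ in $j^*T_\I^{poly}$, and take the wedge product of all polyvectors. The result lies in $H^\bullet(Y,j^*(T_\I^{poly}\ot\det N)\ot\det C)$. Since $\det C=j^!\O_\I$, the Gysin map sends it to an element $\alpha\star_Y\beta$ of $\HT^\bullet(\X)$.
\end{definition}

\section{The Hochschild cohomology as a graded module}\label{sect:module}

\subsection{Coordinates on $\G$ and $\G^2$}

Let $S_Y=(T^g\oplus T^h\oplus E)[-1]$, a derived stack over $Y$, with tautological coordinates $(\xi,\eta,z)$.

\begin{proposition}\label{prop:coord}
The following maps are isomorphisms in $\mathcal C$:
\[
T_\I[-1]\to\G,\quad \xi\mapsto e^\xi g;\qquad\qquad
\coprod\nolimits_YS_Y\to\G^2,\quad(\xi,\eta,z)\mapsto(e^\xi g,\ e^ze^\eta he^{-z}).
\]
\end{proposition}

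\begin{proof}
Both are isomorphisms on classical truncations, so it suffices to compare tangent complexes along the truncations. For $\G$ the complex is $1-g:T\to T$, and $T^g$ maps isomorphically to its kernel and to its cokernel.

For $\G^2$ the complex is $(1-g,1-h):T\to T\oplus T$, with kernel $T_Y$. The linear part of our map is $(\xi,\eta+(1-h)z)$. So we need the map
\[
T^g\oplus T^h\oplus E\oplus N_Y\to T\oplus T,\qquad(\xi,\eta,z,v)\mapsto\big(\xi+(1-g)v,\ \eta+(1-h)(z+v)\big)
\]
to be bijective. The ranks agree. On a fibre, an element of the kernel has $\xi=\eta=0$, $v\in T^g$ and $z+v\in T^h$. Hence $z=0$ and $v\in T_Y$.
\end{proof}

Since $\iota^!\O_\X=\det N$, the first map gives $\D\cong\iota_*(T_\I^{poly}\ot\det N)$. On cohomology this is the Hochschild--Kostant--Rosenberg isomorphism (cf.\ \cite{ACH,FPSS}), by which we now identify $\HT^\bullet(\X)$ and $\HH^\bullet(\X)$ as modules. The ideal $\n:=\n(\G)=\bigoplus_{i\ge1}H^i(\I,\Omega^i_\I)$ acts by contraction. If $\lambda\equiv1\pmod M$ then $(e^\xi g)^\lambda=e^{\lambda\xi}g$, so $[\lambda]_*$ is multiplication by $\lambda^q$ in polyvector degree $q$.

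\subsection{Duality on the derived intersection}\label{sect:excess}

Let $W$ be the part of the derived fibre product $\I\times_\X\I$ supported on $Y$, and let $\rho:E[-1]\to Y$ be the projection. The maps $g\rho,h\rho:E[-1]\to\I$, with their composites to $\X$ identified by $e^z$, define a map $E[-1]\to W$. It is an isomorphism, because the tangent complex of $W$ is $T^g\oplus T^h\to T$. By (G2), the map $S_Y\to\G^2$ is its base change.

We now have two descriptions of the invertible object $\pi^!\O_\X$ on $W$. The K\"unneth formula gives $\rho^*(\det N_g\ot\det N_h)$. Duality for $E[-1]\to Y\to\X$ gives $\rho^*(\det E\ot\det N_Y)$.

\begin{lemma}\label{lem:excess}
The two descriptions differ by the first isomorphism in \eqref{eq:det}, times an element of $1+\n(W)$.
\end{lemma}

\begin{proof}
It suffices to compare them on $Y$, and this is a local question. Choose equations $(f,f')$ and $(f,f'')$ for the two fixed loci such that $(f,f',f'')$ is a regular sequence defining $Y$. Then $\O_W$ is the Koszul algebra on odd variables $\epsilon_1,\epsilon',\epsilon_2,\epsilon''$, and the cycles $\epsilon_2-\epsilon_1$ form a basis of $\pi_1\O_W$.

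By functoriality along the functions $f$, these cycles correspond to $df\in E^\vee$ up to the universal sign in $\pi_1\A_e=\Omega$. We fix that sign so that they correspond to $df$. The first description takes the top coefficient in the variables $(\epsilon_1,\epsilon';\epsilon_2,\epsilon'')$. On the top homotopy sheaf, the second takes it in the variables $(\epsilon_2-\epsilon_1;\epsilon_1,\epsilon',\epsilon'')$. This linear change of variables is the first sequence of Lemma \ref{lem:seq}.
\end{proof}

\section{The leading term of the cup product}\label{sect:leading}

Let $1_Y$ be the idempotent function on $\G^2$ supported on $S_Y$, and put $\alpha*_Y\beta=m_*(1_Y\cdot\alpha\ot\beta)$. The cup product is $\sum_Y*_Y$.

\begin{proposition}\label{prop:leading}
Let $\alpha,\beta$ have polyvector degrees $q,q'$. The component of $\alpha*_Y\beta$ in polyvector degree $q+q'+c+u$ vanishes unless $r-\nu\le u\le r/2$. For $u=r/2$ it equals $\alpha\star_Y\beta$.
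\end{proposition}

\begin{proof}
If $\alpha,\beta$ have degrees $i,i'$ in sheaf cohomology, then by \eqref{eq:det} this component has degree
\begin{equation}\label{eq:degree}
i+i'+c+r-u
\end{equation}
in sheaf cohomology. This gives the lower bound on $u$.

Write $S=S_Y$ and $z=z_R+z_C$. Give $z_R$ weight $1$, and give $\xi,\eta,z_C$ weight $2$. This grades the functions on $S$ and the module $H^{-1}(S,T)$, on which the operations in \eqref{eq:BCH} add weights. It also grades the space of distributions
\[
H^\bullet\big(Y,(T^g\oplus T^h\oplus E)^{poly}\ot\det N_Y\big),
\]
where a polyvector gets the weight of the functions with which it pairs. Multiplication by $\n(S)$ strictly lowers the weight of a distribution.

\emph{Step 1: the inputs.} By K\"unneth, $1_Y\cdot\alpha\ot\beta$ is the product of the pullbacks of $\alpha$ and $\beta$ along the two projections $W\to\I$. Both projections factor through $\rho$. By Lemma \ref{lem:excess} this distribution is therefore an element of $1+\n(S)$ times
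\[
\delta=\alpha|_Y\cdot\beta|_Y\in H^\bullet\big(Y,(T^g\oplus T^h)^{poly}\ot\det E\ot\det N_Y\big).
\]
The weight of $\delta$ is $2(q+q'+c)+r$.

\emph{Step 2: the multiplication map.} As an element of $\G(S)$ we have $m=e^\xi e^{gz}e^{g\eta}e^{-ghz}gh$. Put $w=w(z_R)$. Then
\[
e^{-w}me^w=e^{-w}e^\xi e^{gz}e^{g\eta}e^{-ghz}e^{ghw}gh=:e^vgh.
\]
The exponents of weight one are $(v_1,\dots,v_4)=(-w,gz_R,-ghz_R,ghw)$, and their sum is zero. Hence
\[
\sum\nolimits_{i<i'}[v_i,v_{i'}]=[v_1,v_2]+[v_3,v_4]=[gz_R,w]-gh[z_R,w].
\]
So $v$ starts in weight two, and the part of $P_{gh}v$ of weight two is
\begin{equation}\label{eq:zeta}
\zeta_2=P_{gh}\xi+P_{gh}g\eta+z_C+\tfrac12P_{gh}[(g-1)z_R,w].
\end{equation}
Here $z_C$ is identified with its image under $E\to C$.

Write the lowest weight term of $(1-P_{gh})v$ as $(1-gh)w'$. Conjugation by $e^{-w'}$ removes this term, and otherwise changes $v$ only in higher weight. After finitely many steps we find that $m$ is conjugate under $\G_e(S)$ to $m'=e^\zeta gh$, where $\zeta\in H^{-1}(S,T^{gh})$ is $\zeta_2$ plus terms of higher weight.

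\emph{Step 3: removing the conjugation.} By (G2), $m$ and $m'$ have the same underlying map $S\to\G$ and differ by an automorphism of $\pi:S\to\X$. This automorphism acts on the invertible object $\pi^!\O_\X$ by a unit $f$, and $m_*=m'_*\circ f^{\pm1}$ on distributions. The automorphism is trivial on $Y$, since $\G_e(Y)=1$. Taking the $!$-pullback to $Y$ gives $f|_Y=1$. Thus $\alpha*_Y\beta=m'_*(f'\delta)$ for some $f'\in1+\n(S)$.

\emph{Step 4: the pushforward.} The map $m'$ is $\zeta:S\to T^{gh}[-1]$ followed by the base change of $j$. Pushforward along the latter is the Gysin map, which preserves polyvector degree. Give the coordinate on $T^{gh}[-1]$ weight $2$. Then $\zeta^*$ does not lower weights, and its weight preserving part is $\zeta_2^*$. Dually, $\zeta_*(f'\delta)$ is $(\zeta_2)_*\delta$ plus terms of lower weight. This gives $u\le r/2$ and identifies the component with $u=r/2$.

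The map $\zeta_2$ is a sum of four maps, each defined on one factor of $S$. So $(\zeta_2)_*\delta$ is a wedge product of four pushforwards. The term $z_C$ contributes the inclusion $\det C\subset(T^{gh})^{poly}$. Wedging with $\det C$ kills $C$, so we may compose the other three maps with $P_H$. They then contribute $\bar\alpha$, $\bar\beta$ and $\Pf(Q)$.
\end{proof}

\section{Galois symmetries of the cup product}\label{sect:galois}

Let $\Lambda$ be the ring of integers of the unramified extension $\Q_p(\zeta_M)$. In this section we assume that $k$ is a $\Lambda$-algebra.

\subsection{Tangential maps and their Jacobians}

A \emph{tangential map} is a tuple $\ba=(\lambda;a_1,\dots,a_n)$, where $\lambda\in\widehat\Z^\times$ and $a_i\in\hF_n$ has exponent sum zero in $x_i$. By Lemma \ref{lem:words} it defines
\[
\ba:\G^n\to\G^n,\qquad \ba(x)_i=a_i(x)\,x_i^\lambda\,a_i(x)^{-1}.
\]
The composite $\bb\ba$ has conjugators $b_i(\ba(x))a_i(x)$. We also allow composition with permutations of the variables. An example is the braid generator $B(x,y)=(xyx^{-1},x)$, which is $(1;1,x)$ followed by the flip. Profinite pure braids act by tangential maps with $\lambda=1$.

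Put $\Psi=[\lambda]_*^{-1}:\D\to\D$. Define $\ba^\sharp$ as the composite
\[
\D^{\ot n}\xrightarrow{\Psi^{\ot n}}\D^{\ot n}\longrightarrow\A^{\ot n}\ot\D^{\ot n}\xrightarrow{(a_1,\dots,a_n)^*\ot1}\A^{\ot n}\ot\D^{\ot n}\longrightarrow\D^{\ot n}.
\]
The second arrow is the coaction $\delta\mapsto(a\mapsto a^{-1}\delta)$ for the factorwise action of $\G^n$. The last is multiplication of distributions by functions. For a permutation, $\sharp$ permutes the factors.

If one thinks of $\D$ as the sections of a conjugation equivariant sheaf on $\G$, then $\ba^\sharp$ is pullback of sections along $\ba$. Indeed, the action $\A\ot\D\to\D$ and the map $\Psi$ are equivariant by (G1), and $\Psi$ is semilinear over $[\lambda]^*$. Together with (G2) this gives
\begin{equation}\label{eq:sharp}
\ba^\sharp(f\delta)=(f\circ\ba)\,\ba^\sharp\delta,\qquad \ba^\sharp\bb^\sharp=(\bb\ba)^\sharp,\qquad
\ba^\sharp(\alpha_1\ot\dots\ot\alpha_n)=\Psi\alpha_1\ot\dots\ot\Psi\alpha_n.
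\end{equation}
Formulas with $f$ and $\delta$ abbreviate equalities of morphisms in $D(\X)$. In the last formula the $\alpha_i$ are Hochschild classes. They are morphisms from $\O_\X$ to shifts of $\D$, so they are invariant by (G1).

Since $\A$ is dualizable, a function on $\G^n$ is the same as a morphism $\D^{\ot n}\to\O_\X$. Define the \emph{Jacobian} $J_\ba$ by $\langle J_\ba,\delta\rangle=\langle1,\ba^\sharp\delta\rangle$. From \eqref{eq:sharp} we get
\begin{equation}\label{eq:jac}
\ba_*\ba^\sharp\delta=J_\ba\delta,\qquad J_{\bb\ba}=(J_\ba\circ\bb^{-1})J_\bb\quad\text{for invertible }\bb.
\end{equation}

\begin{lemma}\label{lem:braid}
Braids and profinite pure braids have Jacobian $1$.
\end{lemma}

\begin{proof}
In $(1;1,x)^\sharp$ only the second factor is acted on, and the resulting function multiplies only the first. Pairing the second factor with $1$ is equivariant, so it removes the action. Thus $J_B=1$, and \eqref{eq:jac} handles all braids.

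The conjugators of profinite pure braids lie in one profinite subgroup $\Gamma e^{\mathfrak v}\subset\G(\G^n)$, as in Lemma \ref{lem:words}. On each coset of $(e^{\mathfrak v})^n$ the morphism $(a_1,\dots,a_n)^*$ is polynomial in the coefficients with respect to generators of $\mathfrak v$. So the Jacobian is a continuous function with values in a finitely generated $\Z_p$-module, and we conclude by density.
\end{proof}

By Proposition \ref{prop:GT}, each $\sigma\in\Gal(\overline\Q/\Q)$ gives an invertible tangential map $\Theta=(\lambda;a_1,a_2)$ with $m\Theta=[\lambda]m$. Here $\lambda=\lambda(\sigma)$ is the cyclotomic character. Put $J=J_\Theta$. Then \eqref{eq:jac} gives
\begin{equation}\label{eq:key}
[\lambda]_*\,m_*\,\Theta^\sharp=m_*\circ J .
\end{equation}

\begin{lemma}\label{lem:cocycle}
One has $J(x,y)J(xy,z)=J(y,z)J(x,yz)$ and $J(xyx^{-1},x)=J(x,y)$.
\end{lemma}

\begin{proof}
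We use the maps $\Theta_L,\Theta_R$ of Proposition \ref{prop:GT}. Let $\ba=(1;a_1(xy,z),a_1(xy,z),a_2(xy,z))$, so that $\Theta_L^\sharp=\ba^\sharp(\Theta^\sharp\ot\Psi)$. The map $m_*$ is equivariant and is linear over $\A$ via $m^*$. Hence $(m_*\ot1)\ba^\sharp=(1;a_1,a_2)^\sharp(m_*\ot1)$. With \eqref{eq:key} this gives
\[
(m_*\ot1)\Theta_L^\sharp=(1;a_1,a_2)^\sharp(\Psi m_*J\ot\Psi)=\Theta^\sharp(m_*J\ot1).
\]
Pairing with $1$ yields $J_{\Theta_L}=J(x,y)J(xy,z)$. In the same way $J_{\Theta_R}=J(y,z)J(x,yz)$. These agree by Proposition \ref{prop:GT}(ii), \eqref{eq:jac} and Lemma \ref{lem:braid}. Likewise part (iii) of that proposition gives $J\circ B^{-1}=J_{B\Theta}=J$.
\end{proof}

\subsection{The Jacobian on the classical truncation}

Let $L$ be the number field of Proposition \ref{prop:GT}(iv), which is unramified at $p$, and put $\Gal_L=\Gal(\overline\Q/L)$. For $\sigma\in\Gal_L$ the words $a_1,a_2$ take values in $\G_e$, and $\Theta$ is the identity on the classical truncation of $\G^2$.

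Fix $Y$, and let $\Pi$ be the kernel of $\hF_2\to H$, $(x,y)\mapsto(g,h)$. The subgroup $\Pi\rtimes\Gal_L$ of $\pi_1(\mathbb P^1_L\setminus\{0,1,\infty\})=\hF_2\rtimes\Gal_L$ defines an $H$-cover over $L$. Let $A$ be the Jacobian variety of its smooth compactification. For $\ell\ne p$ the Tate module $T_\ell A$ is a subquotient of the maximal prime-to-$p$ quotient of $\hF_2$, so it is unramified above $p$. By the criterion of N\'eron--Ogg--Shafarevich \cite{ST}, $A$ has good reduction above $p$.

\begin{proposition}\label{prop:constant}
For $\sigma\in\Gal_L$ one has $J|_Y=\lambda(\sigma)^c\,\theta_Y(\sigma)$. Here $\theta_Y:\Gal_L\to\Lambda^\times$ is the determinant of a rank $r$ summand of a sum of copies of the Galois module $T_pA\ot\Lambda$.
\end{proposition}

\begin{proof}
We compute $J=\Theta_*\Theta^\sharp$ on the top cohomology sheaf of $1_Y(\D\ot\D)$, which is the pushforward of a line bundle on $Y$. There $\Psi\ot\Psi$ acts by $\lambda^{-\rk T^g-\rk T^h}$. The operator $(1;a_1,a_2)^\sharp$ acts trivially, because its effect in top degree depends only on the classical truncations of $a_1$ and $a_2$.

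The map $\Theta_*$ acts by the same scalar as $\Theta^*$ does on the top homotopy sheaf of $\O_{S_Y}$. This is the determinant of $\Theta$ on the first cohomology $\mathcal H=H^1(\hF_2,T|_Y)$ of the tangent complex. To first order, a homomorphism $\hF_2\to\G(S_Y)$ lifting $\hF_2\to H$ is a cocycle $\phi$, and $\Theta$ replaces $\phi$ by $\phi\circ\sigma$.

Consider the map
\[
\mathcal H\to T^g\oplus T^h\oplus T^{gh},\qquad\phi\mapsto\big(P_g\phi(x),\,P_h\phi(y),\,P_{gh}\phi(xy)\big).
\]
In the coordinates of Proposition \ref{prop:coord} it sends $(\xi,\eta,z)$ to $(\xi,\eta,P_{gh}(\xi+g\eta+(g-1)z))$. So its kernel is $R$, and its image is a bundle of rank $\rk T^g+\rk T^h+c$. Now $\sigma$ sends $x$, $y$ and $xy$ to $\Pi$-conjugates of their $\lambda$-th powers, so it acts on the image by $\lambda$. Therefore $J|_Y=\lambda^c\det(\sigma|R)$.

As $|H|$ is invertible, $\mathcal H$ consists of the $H$-equivariant homomorphisms from $\Pi$ to $T|_Y$. The subbundle $R$ consists of those which kill the loops around the punctures. Thus $R=\Hom_{\Z_p[H]}(T_pA,T|_Y)$. The ring $\Lambda[H]$ is a product of matrix algebras. Hence $T|_Y=\bigoplus_VV\ot_\Lambda M_V$, where $V$ runs over the irreducible lattices and the $M_V$ are vector bundles. So $\det(\sigma|R)$ is the determinant of $\sigma$ on $\bigoplus_V\Hom_H(V,T_pA\ot\Lambda)^{\oplus\rk M_V}$, which has rank $r$.
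\end{proof}

\subsection{The unipotent part of the Jacobian}

\begin{proposition}\label{prop:coboundary}
Suppose $K\in1+\n(\G^2)$ satisfies the two identities of Lemma \ref{lem:cocycle}. Then $K(x,y)=\gamma(x)\gamma(y)\gamma(xy)^{-1}$ for some $\gamma\in1+\n$.
\end{proposition}

\begin{proof}
First restrict to $\G_e^2=(T\oplus T)[-1]$. The cocycle identity gives $K(x,1)=K(1,y)=K(1,1)$, and $K(1,1)=1$ since $\n(\X)=0$. So the lowest term $\kappa$ of $K-1$ has polynomial degree $n\ge2$. It lies in an $n$-th cohomology group, so $n\le\nu<p$.

The function $\kappa$ is a symmetric cocycle for addition. Put $\kappa'(\xi)=\sum_{i=1}^{n_0-1}\kappa(i\xi,\xi)$. Multiplication by $n_0$ is an endomorphism of the commutative extension defined by $\kappa$, and this says that
\[
(n_0-n_0^n)\,\kappa(\xi,\eta)=\kappa'(\xi)+\kappa'(\eta)-\kappa'(\xi+\eta).
\]
The scalar on the left is a unit. Coboundaries satisfy both identities by (G2), so we may divide $K$ by a coboundary to increase $n$. By induction, $K|_{\G_e^2}$ is the coboundary of some $\gamma_e\in1+\n(\G_e)$.

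Now let $S\in\mathcal C$. The cocycle $K$ defines a central extension of $\G(S)$ by $1+\n(S)$, with a section $s$ such that $s(x)s(y)=K(x,y)s(xy)$. The second identity says that $s(x)s(y)s(x)^{-1}=s(xyx^{-1})$. On $\G_e(S)$ the section $s'=\gamma_e^{-1}s$ is a homomorphism. Its image is normal, because $\gamma_e$ is invariant under conjugation by $\G$.

The quotient by this image is a central extension of the finite group $\G(S)/\G_e(S)$, of order prime to $p$, by $1+\n(S)$. Such an extension splits uniquely. So $s'$ extends uniquely to a splitting over $\G(S)$. By uniqueness the ratio $\gamma=s/s'$ is natural in $S$. By Yoneda's lemma it is an element of $1+\n$, and its coboundary is $K$.
\end{proof}

The image of $(\lambda,(\theta_Y)_Y):\Gal_L\to\Z_p^\times\times\prod_Y\Lambda^\times$ is the product of a pro-$p$ group and a finite group $\Sigma$ of order prime to $p$.

\begin{theorem}\label{thm:symmetry}
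For each $(\lambda,(\theta_Y))\in\Sigma$ there is $\gamma\in1+\n$ such that $\Phi=\gamma\circ[\lambda]_*$ satisfies
\begin{equation}\label{eq:Phi}
\Phi(\alpha*_Y\beta)=\lambda^c\theta_Y\cdot\Phi\alpha*_Y\Phi\beta\qquad\text{for all }Y,\alpha,\beta.
\end{equation}
\end{theorem}

\begin{proof}
Choose $\sigma\in\Gal_L$ with the given image. By Proposition \ref{prop:constant}, $J=K\sum_Y\lambda^c\theta_Y1_Y$ with $K\in1+\n(\G^2)$. We have $K^{|\Sigma|}=J^{|\Sigma|}$, so by unique divisibility $K$ satisfies the identities of Lemma \ref{lem:cocycle}. Take $\gamma$ from Proposition \ref{prop:coboundary}. Apply \eqref{eq:key} to $1_Y\cdot\alpha\ot\beta$, and use \eqref{eq:sharp} and $1_Y\circ\Theta=1_Y$. This gives
\[
[\lambda]_*(\Psi\alpha*_Y\Psi\beta)=\lambda^c\theta_Y\,\gamma^{-1}(\gamma\alpha*_Y\gamma\beta).
\]
Now replace $\alpha,\beta$ by $[\lambda]_*\alpha,[\lambda]_*\beta$.
\end{proof}

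\section{The cup product on $\HH^\bullet(\X)$}\label{sect:proof}

\subsection{The proof of Theorem \ref{thm:main} over $\Lambda$-algebras}\label{sect:mainproof}

Since $\n^{\nu+1}=0$ and $\nu!$ is invertible, the exponential series identifies $\n$ with $1+\n$.

\begin{lemma}\label{lem:der}
Let $\circ$ be one of the operations $*_Y$ or $\star$, and let $D\in\n$. Then $e^D$ preserves $\circ$ if and only if $D$ is a derivation of $\circ$.
\end{lemma}

\begin{proof}
The operator $D$ raises the degree in sheaf cohomology, and by \eqref{eq:degree} the operation $\circ$ does not lower it. So $e^{tD}(\alpha\circ\beta)-e^{tD}\alpha\circ e^{tD}\beta$ is a polynomial in $t$ of degree at most $\nu$. If $e^D$ preserves $\circ$, the polynomial vanishes at $t=0,\dots,\nu$, hence identically. Its linear term is the Leibniz rule. Conversely, the Leibniz rule makes every coefficient vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} when $k$ is a $\Lambda$-algebra]
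The group $(1+\n)\rtimes\Sigma$ acts on $\HT^\bullet(\X)$ by the operators $\gamma\circ[\lambda]_*$. The elements satisfying \eqref{eq:Phi} form a subgroup, which surjects onto $\Sigma$ by Theorem \ref{thm:symmetry}. By Lemma \ref{lem:der} the kernel is a $\Z_p$-module, so the surjection splits. Since $H^1(\Sigma,1+\n)=0$, the splitting is conjugate to the obvious copy of $\Sigma$. Thus there is a single $\tau\in1+\n$ such that $\Phi=\tau[\lambda]_*\tau^{-1}$ satisfies \eqref{eq:Phi} for every element of $\Sigma$.

Put $\alpha\circ_Y\beta=\tau^{-1}(\tau\alpha*_Y\tau\beta)$. Since $\tau-1$ lowers polyvector degree and preserves total degree, Proposition \ref{prop:leading} holds for $\circ_Y$ as well. Let $\alpha,\beta$ have polyvector degrees $q,q'$, and let $\omega_u$ be the component of $\alpha\circ_Y\beta$ in polyvector degree $q+q'+c+u$. Then \eqref{eq:Phi} reads
\[
(\lambda^u-\theta_Y)\,\omega_u=0\qquad\text{for all }(\lambda,(\theta_Y))\in\Sigma.
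\]
Suppose $r-\nu\le u<r/2$, so that $r-u\le p-2$. By Proposition \ref{prop:weights} the characters $\lambda^u$ and $\theta_Y$ differ modulo $p$. Reduction modulo $p$ kills the pro-$p$ part of their image, so they already differ modulo $p$ on $\Sigma$. Hence $\omega_u=0$. Only $u=r/2$ remains, and $\circ_Y=\star_Y$.

The statement about the second grading follows from \eqref{eq:det}.
\end{proof}

\subsection{Change of base}\label{sect:descent}

Let $k'$ be a $k$-algebra which is free as a module, with a $k$-linear retraction $\varrho:k'\to k$. The modules $\HT^\bullet(\X)$ and $\n$, and both products, commute with this base change, and $\nu$ does not increase. We claim that the theorem over $k'$ implies the theorem over $k$.

Let $e^D$ carry $\star$ to the cup product over $k'$. Over $k'\ot_kk'$ both $e^{D\ot1}$ and $e^{1\ot D}$ do so. By Lemma \ref{lem:der}, $D\ot1-1\ot D$ is a derivation of $\star$. This condition is linear, so applying $1\ot\varrho$ shows that $D-\varrho(D)$ is a derivation. Hence $\tau=e^{\varrho(D)}$ also carries $\star$ to the cup product, and it is defined over $k$. Taking $k'=k\ot_{\Z_p}\Lambda$ completes the proof of Theorem \ref{thm:main}.

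Suppose instead that $k$ is a field of characteristic $0$. Lemma \ref{lem:exp} holds with $n_0=2$ and $\A'=\Omega[1]$, so the constructions of Sections \ref{sect:normal} and \ref{sect:module} apply. Choose a large prime $p$ and a field $k'$ containing both $k$ and $\Q_p$. The argument above then proves the theorem over $k$.

\subsection{The characteristic $d+1$}\label{sect:border}

\begin{proposition}\label{prop:border}
Let $k$ be algebraically closed of odd characteristic $p=d+1$, and let $\X$ be an orbifold with trivial generic stabilizers. Then Theorem \ref{thm:main} holds, apart from its last sentence, for a product $\star+\varepsilon$. The only possibly nonzero components of $\varepsilon$ are maps
\[
H^0(\X,\wedge^qT)\ot H^0(\X,\wedge^{q'}T)\to H^d(\X,\wedge^{q+q'-d}T)
\]
in the untwisted sector.
\end{proposition}

\begin{proof}
Lemma \ref{lem:exp} holds because $\Omega^i=0$ for $i\ge p$. After that lemma we used only $\nu<p$, until the inequality $r-u\le p-2$ in Section \ref{sect:mainproof}.

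If $\omega_u\ne0$, the degree \eqref{eq:degree} is at most the dimension of the component of $\I$ containing $j(Y)$, which is at most $p-1$. So the inequality can fail only if that dimension is $d$ and $i=i'=c=0$. Then $\dim Y=d$, so $g=h=1$, $r=0$ and $u=-d$.
\end{proof}

\appendix

\section{The Galois action on free profinite groups}

We use the following known results.
\begin{enumerate}
\item[(a)] The group $\Gal(\overline\Q/\Q)$ acts continuously on the profinite completion of the operad of parenthesized braids. It fixes objects, commutes with deletion of strands, and raises the full twist on two strands to the power $\lambda$. On the pure braid group on three strands modulo its centre, it induces the Galois action on $\pi_1(\mathbb P^1_{\overline\Q}\setminus\{0,1,\infty\})$ at a standard tangential base point \cite{Dr,Ih,Hor}.
\item[(b)] The induced action on the maximal prime-to-$p$ quotient of this fundamental group is unramified at $p$ \cite[Exp.\ XIII]{SGA}, \cite[\S15]{Del}.
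\item[(c)] In a free profinite group, and in its maximal prime-to-$p$ quotient, the centralizer of a free generator is the closed subgroup it generates \cite{HR}.
\end{enumerate}
By (c), a tangential map is determined by the endomorphism $x_i\mapsto a_ix_i^\lambda a_i^{-1}$ of $\hF_n$. Part (ii) below is the pentagon identity of \cite{AET}. We include the argument because we need arbitrary $\lambda$.

\begin{proposition}\label{prop:GT}
One can identify $\pi_1(\mathbb P^1_{\overline\Q}\setminus\{0,1,\infty\})$ with $\hF_2$, with $x,y,xy$ loops around the punctures, so that each $\sigma$ acts by a tangential map $\Theta=(\lambda;a_1,a_2)$ with the following properties.
\begin{enumerate}
\item[(i)] $\sigma(xy)=(xy)^\lambda$.
\item[(ii)] $\Theta_R=\Theta_L\mathsf p$ for a profinite pure braid $\mathsf p$, where
\begin{align*}
\Theta_L&=\big(\lambda;\ a_1(xy,z)a_1(x,y),\ a_1(xy,z)a_2(x,y),\ a_2(xy,z)\big),\\
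\Theta_R&=\big(\lambda;\ a_1(x,yz),\ a_2(x,yz)a_1(y,z),\ a_2(x,yz)a_2(y,z)\big).
\end{align*}
\item[(iii)] $B\Theta=\Theta\mathsf p'B$ for a profinite pure braid $\mathsf p'$.
\item[(iv)] There is a number field $L$, unramified at $p$, such that for $\sigma\in\Gal_L$ one has $\lambda\equiv1\pmod M$, and $a_1,a_2$ vanish identically on groups of order dividing $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w$ be a parenthesized word in $n$ letters, and add a strand $0$ on its left. The profinite pure braids on $0\,w$ which become trivial when strand $0$ is deleted form a group $\hF_w\cong\hF_n$, preserved by $\sigma$. Its standard generators are $x_i=e_i^{-1}t_ie_i$. Here $e_i$ carries strand $0$ over the others so as to replace $i$ by $(0\,i)$, and $t_i$ is the full twist of $(0\,i)$. We choose orientations so that $x_1\cdots x_n$ is the twist of $0$ around $w$.

By (a), $\sigma t_i=t_i^\lambda$ and $\sigma e_i=e_ia_i^{-1}$ with $a_i\in\hF_w$. Deleting all strands except $0$ and $i$ shows that $a_i$ has exponent sum zero in $x_i$. So $\sigma$ acts by a tangential map $\Theta_w$. Put $\Theta=\Theta_{12}$. The group $\hF_{12}$ maps isomorphically to the pure braid group modulo its centre, which gives the identification. The twist $xy$ is a cabling of the full twist on two strands, which gives (i).

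For $w=(12)3$ and $w=1(23)$, each $e_i$ is a composite of operadic images of the two arrows used for $12$. Applying $\sigma$ to these composites gives $\Theta_w=\Theta_L$ and $\Theta_w=\Theta_R$ respectively. A parenthesized braid $\varphi:w\to w'$ carries $\hF_w$ to $\hF_{w'}$ by the Artin action of its underlying braid, and $\sigma\varphi$ differs from $\varphi$ by a profinite pure braid. Taking $\varphi$ to be the associator gives (ii), and taking the braiding gives (iii).

The conditions in (iv) define an open subgroup. By (b) and (c) it contains every inertia group above $p$.
\end{proof}

\section{Determinants of Tate modules modulo $p$}

We give the cyclotomic character Hodge--Tate weight $1$, and use two results of $p$-adic Hodge theory. First, the Tate module of an abelian variety with good reduction is crystalline with weights $0$ and $1$ \cite{Fon}. Second, let $\psi$ be a crystalline character of the Galois group of a finite extension $L_v/\Q_p$, with weights $n_\jmath$ at the embeddings $\jmath:L_v\to\overline\Q_p$. With the appropriate normalization of local reciprocity, the restriction of $\psi$ to the units of $L_v$ is $t\mapsto\prod_\jmath\jmath(t)^{n_\jmath}$; see \cite[Ch.\ III, Appendix]{Ser} and \cite[Appendix B]{Con}.

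\begin{proposition}\label{prop:weights}
Let $L$ be a number field unramified at $p$, and let $A/L$ be an abelian variety with good reduction above $p$. Let $\theta$ be the determinant of a rank $r$ summand of a sum of copies of $T_pA\ot\Lambda$. If $u$ is an integer with $u<r/2$ and $r-u\le p-2$, then $\theta\not\equiv\lambda^u\pmod p$.
\end{proposition}

\begin{proof}
Suppose that $\psi=\theta\lambda^{-u}$ is trivial modulo $p$. Let $v\mid p$ be a place of residue degree $f$. Then $\psi$ is crystalline at $v$, with weights in $[-u,r-u]$. Since $u<r-u$, these have absolute value at most $p-2$.

As $L_v$ is unramified, we can order its embeddings by powers of Frobenius. Let $m_0,\dots,m_{f-1}$ be the corresponding weights. Triviality modulo $p$ on the units says that $p^f-1$ divides $\sum m_ip^i$. This sum has absolute value less than $p^f-1$, so it is zero. Reducing modulo $p$ repeatedly shows that every $m_i$ is zero. Thus $\psi$ is unramified above $p$.

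At the other places the image of inertia under $\psi$ is finite, and almost always trivial. By finiteness of the class group, $\psi$ has finite order. But let $v'\nmid p$ be a place of good reduction. By Weil's theorem, the value of $\psi$ on an arithmetic Frobenius at $v'$ has complex absolute value $(Nv')^{r/2-u}\ne1$. This is a contradiction.
\end{proof}

\end{document}
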